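# The Fujishige–Wolfe algorithm simulates the simplex method and is exponential for minimum cut

Claude

*Autonomous unpublished manuscript*

**Abstract.** Disser and Mosis showed that Wolfe's minimum-norm-point method, run on suitable point sets, simulates the simplex method. We show that this already happens on base polytopes of submodular functions, even of graph cut functions, with the greedy algorithm choosing among all vertices. We also construct an $N$-element cut function on which the Fujishige–Wolfe algorithm needs $\Omega(1.618^N)$ iterations from every starting vertex. Finally, from any single starting point in dimension $D$, some insertion order makes Wolfe's method stop within $2D+2$ iterations.

## 1. Previous work and new results

Wolfe's method [W] finds the point of minimum norm in the convex hull of finitely many *atoms*. The Fujishige–Wolfe algorithm for submodular function minimization [F, FI] is Wolfe's method with the *linopt* insertion rule, applied to the vertices of a base polytope.

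The best previous results are the following.

- Chakrabarty, Jain and Kothari [CJK] proved a pseudopolynomial upper bound for the Fujishige–Wolfe algorithm. The related Lawson–Hanson algorithm is strongly polynomial on network matrices [FKV].
- De Loera, Haddock and Rademacher [DHR] proved an exponential lower bound for Wolfe's method with the *minnorm* rule on general point sets.
- Disser and Mosis [DM, Theorem 1] turn every bounded nondegenerate linear program into a point set on which the Wolfe runs from a given corral are in bijection with the simplex runs. This gives an exponential lower bound for linopt on general point sets.

These lower bounds do not apply to base polytopes. Open Problem 2 of [DM] asks for a superpolynomial lower bound there, and to our knowledge none was known. Open Problem 1 of [DM] asks whether some insertion rule needs only polynomially many major cycles.

Call a rational program $\min\{c\cdot x: Ax=b,\ x\ge0\}$, with $A\in\mathbb Q^{m\times n}$ of rank $m\geq1$, *admissible* if its feasible region is nonempty and bounded and all feasible bases are nondegenerate. Write $\bar c_j$ for the reduced costs at a basis $B$, and put $\hat B=B\cup\{n+1\}$.

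A *cut function* has the form
$$f(X)=\sum_{v\in X}d_v+\sum_{(s,t)}u_{st}\,[t\in X,\ s\notin X],\qquad u_{st}\ge0 .$$
Up to an additive constant, this is the cut capacity in a network with two additional terminals.

Our first theorem carries the theorem of [DM] to base polytopes.

**Theorem 1 (simulation).** From an admissible program and a feasible basis $B_0$, one can compute in polynomial time two integer-valued submodular functions on $O(n)$ elements:

- a cut function $f^{\rm cut}$;
- a function $f^{\max}$, which is a cut function plus one term $\Lambda\min\{1,|X\cap J|\}$.

Each of the two base polytopes has a set $Q$ of $O(n)$ vertices, a vertex $q_0\in Q$, and a labelling of some other vertices by $1,\dots,n+1$, with the properties below. A set *represents* $B$ if it consists of $Q$ and one vertex of each label in $\hat B$.

**(a)** Every set representing a feasible basis $B$ is a corral. If $\bar c_j<0$, every vertex labelled $j$ is improving. Inserting it causes exactly one minor cycle, and the new corral represents the basis obtained by pivoting on $j$.

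**(b)** There are vertices $p_1,\dots,p_{n+1}$ such that, on the atoms $Q\cup\{p_1,\dots,p_{n+1}\}$, the Wolfe runs from the corral representing $B_0$ are in bijection with the simplex runs from $B_0$.

**(c)** On $f^{\max}$, the Fujishige–Wolfe algorithm started at the single vertex $q_0$ reaches a corral representing $B_0$ in $O(n)$ major cycles. It then performs the pivots of Dantzig's rule (ties to the least index), one per major cycle, until an optimal basis is represented.

**(d)** Suppose no nonbasic reduced cost vanishes at a feasible basis. On $f^{\rm cut}$, the Fujishige–Wolfe algorithm started at $q_0$ reaches a corral representing $B_0$. From then until an optimal basis is represented, each major cycle either performs the pivot of Bland's rule or leaves the represented basis unchanged.

Part (b) recovers the bijection of [DM] among the vertices of a base polytope, in dimension $O(n)$ instead of $m+1$. In (c) and (d), all vertices are available to the algorithm. The algorithm may continue after the simulated run ends, and we make no claim about that part.

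**Theorem 2 (minimum cut).** For every $N\ge4$ there is a cut function on $N$ elements, with integer data of $O(N^3\log N)$ bits each, on which the Fujishige–Wolfe algorithm performs at least $\mathrm{Fib}_{N-2}=\Omega(1.618^N)$ major cycles. This holds for every starting vertex and every way of breaking ties.

Here $\mathrm{Fib}_1=\mathrm{Fib}_2=1$. Theorem 2 solves Open Problem 2 of [DM].

**Theorem 3 (short runs).** For every finite set of atoms in $\mathbb Q^D$ and every starting atom, one can compute in polynomial time an ordering of the atoms such that Wolfe's method, always inserting the first improving atom, stops within $2D+2$ major cycles.

This answers Open Problem 1 of [DM] for the usual start at one atom. The ordering is found by convex quadratic programming, so it gives no strongly polynomial algorithm. Theorem 3 does not cover arbitrary starting corrals. By [DM], a polynomial bound for those would imply the polynomial Hirsch conjecture, of which OpenAI has reported a disproof (see [CW]). We do not use that report.

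## 2. Preliminaries

**Wolfe's method.** For an affinely independent set $S$, let $w_S$ be the minimum-norm point of its affine hull. The set is a *corral* if all affine coefficients of $w_S$ are positive. An atom $q$ is *improving* if its *gap* $w_S\cdot q-\|w_S\|^2$ is negative.

A *major cycle* adds an improving atom to the current corral. While the current set is not a corral, a *minor cycle* moves the current point towards the affine minimizer as far as the coefficients stay nonnegative, and deletes an atom with coefficient zero. Finally the point moves to the affine minimizer of the new corral. The linopt rule inserts a *greedy* atom, that is, one minimizing $w_S\cdot q$.

We use the following standard facts [W; DHR, §1.1].

- **(W1)** Atoms of $S$ have gap zero. The point of a corral is optimal if and only if no atom is improving.
- **(W2)** The norm of the current point never increases, and each major cycle strictly decreases it. Hence the method terminates.
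- **(W3)** If $q$ is inserted at $S$, the next corral $S'$ satisfies $q\in S'\subseteq S\cup\{q\}$. Indeed, $S'\subseteq S$ would contradict (W2).

**Base polytopes.** The base polytope of a submodular function $f$ on $V$, with $f(\emptyset)=0$, is
$$P(f)=\{x\in\mathbb R^V:\ x(V)=f(V),\ x(X)\le f(X)\text{ for all }X\subseteq V\}.$$
Its vertices arise from the orderings of $V$ by the greedy algorithm, and $P(f+g)=P(f)+P(g)$ [F].

The function $u[t\in X,s\notin X]$ has base polytope $[0,u](e_t-e_s)$. The function $\min\{1,|X\cap J|\}$ has base polytope $\operatorname{conv}\{e_j:j\in J\}$. Adding a modular function translates the polytope.

A vertex of a Minkowski sum is uniquely a sum of vertices of the summands. It minimizes a linear function if and only if each of these vertices does.

## 3. Proof of Theorem 1

We first encode the program as a least-squares problem. We then make Wolfe's method collect a set $Q$ of vertices that it keeps throughout the simulation. In effect, this projects the base polytope along the affine hull of $Q$, and the projection contains the least-squares problem.

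### 3.1 Small parameters

We will twice prove statements for all sufficiently small values of a parameter. Both times, a suitable value can be computed in polynomial time, for the following reason.

The coordinates of all vectors involved are Laurent polynomials in the parameter, with polynomially bounded degree and, over a common denominator, polynomially bounded coefficient length. Vertices are indexed by orderings of $V$, independently of the parameter.

Each statement concerns single steps with at most one minor cycle. It is therefore a Boolean combination of sign conditions on the following quantities:

- capacities and Gram determinants;
- coefficients of least-squares solutions or affine minimizers;
- inner products of residuals or affine minimizers with the given vectors, and differences of these;
- $2\times2$ minors of two coefficient vectors, which decide the ratio test.

By Cramer's rule, each quantity is a quotient of integer polynomials with coefficients at most $2^\ell$ in absolute value, for an a priori polynomial bound $\ell\ge1$. A nonzero polynomial of this kind has no root in $(0,2^{-\ell-1}]$, because its lowest-order term dominates there. All signs are constant on this interval, so the value $2^{-\ell-1}$ works.

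### 3.2 From the program to least squares

Given vectors $a_j$ and $\beta$, and a set $F$ indexing linearly independent $a_j$, let $\xi(F)\in\mathbb R^F$ minimize $\|\sum_{j\in F}\xi_ja_j-\beta\|$. We extend $\xi(F)$ by zeros and put
$$r(F)=\sum_{j\in F}\xi_j(F)a_j-\beta,\qquad \rho_j(F)=a_j\cdot r(F).$$
Call such a set $F$ *positive* if $\xi_j(F)>0$ for all $j\in F$.

The next lemma is a variant of the penalty and "shield" constructions of [DM].

**Lemma 4.** One can compute in polynomial time $a_1,\dots,a_{n+1},\beta\in\mathbb Q^{2m+4}$, each with coordinate sum zero, such that the following hold.

1. Every $F\subseteq\hat B_0$ is positive. For $F\subseteq B_0$, the number $\rho_j(F)$ is negative for $j\in\hat B_0\setminus F$ and positive for $j\notin\hat B_0$. The negative values are distinct, and $\rho_{n+1}(F)$ is the one closest to zero.
2. For every feasible basis $B$, the set $\hat B$ is positive and $\rho_j(\hat B)$ has the sign of $\bar c_j$. If $\bar c_j=0$, then $a_j\in\operatorname{span}\{a_i:i\in\hat B\}$. If $B$ is not optimal, Dantzig's entering index is the unique minimizer of $\rho_j(\hat B)$.
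3. Suppose $\bar c_j<0$ at a feasible basis $B$, and $i$ is the leaving index. Then the vectors indexed by $\hat B\cup\{j\}$ are independent. The segment from $\xi(\hat B)$ to $\xi(\hat B\cup\{j\})$ has an interior point at which coordinate $i$ is zero and all other coordinates in $\hat B\cup\{j\}$ are positive.

*Proof.* Pass to the tableau of $B_0$, so that $A_{B_0}=I$, $c_{B_0}=0$ and $b>0$, with rows indexed by $B_0$. Put $b_{n+1}=\min_i b_i$. Add a variable $x_{n+1}\ge0$ of cost zero and the row
$$x_{n+1}-\alpha\sum_{j\in[n]\setminus B_0}x_j=b_{n+1},\qquad\text{where }\ \alpha b_{n+1}=1+\sum_{i\in B_0,\,j\in[n]}|A_{ij}|b_i .$$
The new variable is positive at every feasible point. Hence the feasible bases become the sets $\hat B$, with unchanged reduced costs and pivots. From now on $A,b,c$ denote the enlarged data.

By Cramer's rule, we can choose $\gamma$ of polynomial size with $c\cdot x+\gamma>0$ on the feasible region. For small $\theta>0$ put
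$$a_j=(A_j,\theta c_j),\qquad \beta=(b,-\theta\gamma).$$

For $F\subseteq\hat B_0$ we have $\xi(F)=b_F$ and $r(F)=(-b_{\hat B_0\setminus F},\theta\gamma)$. So $\rho_j(F)=-b_j$ for $j\in\hat B_0\setminus F$. If $n+1\notin F$ and $j\notin\hat B_0$, the choice of $\alpha$ gives $\rho_j(F)\ge1+\theta^2c_j\gamma>0$.

Let $\hat B$ be feasible, with basic solution $x$ and dual vector $y$. Its vectors $a_i$ span the hyperplane with normal $(-\theta y,1)$. Hence
$$r(\hat B)=\eta\,(-\theta y,1),\qquad \eta=\frac{\theta(c\cdot x+\gamma)}{1+\theta^2\|y\|^2}>0 .$$
It follows that $\rho_j(\hat B)=\eta\theta\bar c_j$, and that $a_j$ lies in the hyperplane if $\bar c_j=0$. Also $A\,\xi(\hat B)=b-\eta\theta y$, so $\xi(\hat B)=x+O(\theta^2)$ and $\hat B$ is positive.

If $\bar c_j<0$, then $a_j$ lies outside the hyperplane. Let $d$ be the simplex direction with $d_j=1$, and let $\tau=(c\cdot x+\gamma)/|\bar c_j|$. The vector $x+\tau d$ has residual zero, so it equals $\xi(\hat B\cup\{j\})$.

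The next basic solution has objective value strictly between $-\gamma$ and $c\cdot x$. It is therefore interior to the segment $[x,x+\tau d]$. By nondegeneracy, $i$ is its only zero coordinate in $\hat B\cup\{j\}$. The existence of such a point persists when $x$ is replaced by $\xi(\hat B)=x+O(\theta^2)$. This gives part 3.

Now multiply $a_j$ by $1-j\theta$. This rescales $\xi_j$, preserves the residuals, and multiplies $\rho_j$ by $1-j\theta$. For small $\theta$, it breaks ties among negative values in favour of the least index and preserves strict comparisons. This completes parts 1 and 2.

Finally replace each vector $v$ by $(v,-v)$, which only doubles all inner products. ∎

### 3.3 The base polytopes

Let $C$ be the coordinate set of Lemma 4, and let $u=\mathbf 1_C/|C|$. Let $k$ be the least power of two with $k\ge2(n+1)$.

Take the Sylvester–Hadamard matrix with column set $K$ and pairwise orthogonal rows $h_1=\mathbf 1,h_2,\dots,h_k\in\{\pm1\}^K$. It has a column $o$ whose entries are all $+1$. Choose $n+1$ columns in which $h_k$ equals $-1$, and name them $1,\dots,n+1$. Put $a_v=0$ for all other $v\in K$, including $o$.

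The ground set is $V=C\sqcup K$, and vectors on $C$ or $K$ are extended by zeros. For small $\varepsilon>0$ define
$$g_v=e_v-u-\varepsilon a_v\quad(v\in K),\qquad G\zeta=\sum_{v\in K}\zeta_vg_v\quad(\zeta\in\mathbb R^K).$$
The numbers $\kappa_{vi}=1/|C|+\varepsilon(a_v)_i$ are positive, and $g_v=\sum_{i\in C}\kappa_{vi}(e_v-e_i)$. Put
$$Z=\sum_{v\in K,\ i\in C}[0,\kappa_{vi}](e_v-e_i),\qquad \pi=\tfrac12h_1+\sum_{s=2}^k4^{-s}h_s,\qquad q_0=-G\pi-\varepsilon^2\beta .$$

Our polytope is $P=q_0+Z+Y$, where $Y$ is one of
$$Y^{\max}=\operatorname{conv}\bigl(\{0\}\cup\{\Lambda_j(e_j-e_o):j\in[n+1]\}\bigr),\qquad \Lambda_j=\varepsilon^{-2},$$
$$Y^{\rm cut}=\sum_{j=1}^{n+1}[0,\Lambda_j](e_j-e_o),\qquad \Lambda_j=\varepsilon^{-(n+3-j)} .$$
By Section 2, these give base polytopes of functions $f^{\max}$ and $f^{\rm cut}$ of the stated form, with $J=\{o\}\cup[n+1]$. Clearing denominators at the end does not affect any run.

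Write a vertex of $P$ as $q_0+z+y$, with $z$ a vertex of $Z$ and $y$ a vertex of $Y$. If $y\ne0$, the *label* of the vertex is the least $j\in[n+1]$ with $y_j>0$.

The point $q_0$ is a vertex. It uniquely minimizes any linear function whose coefficients increase in the order $C$, $o$, all other elements. Likewise,
$$p_j=q_0+\Lambda_j(e_j-e_o)$$
is the vertex for the order $C$, $j$, $o$, all other elements.

Let $\chi_s=(h_1+h_s)/2\in\{0,1\}^K$ and $q_s=q_0+G\chi_s$ for $s\in[k]$. Put $Q=\{q_0,\dots,q_k\}$.

Below, asymptotic notation refers to $\varepsilon\to0$ with the program fixed. There are finitely many combinatorial choices, so all estimates are uniform over them.

### 3.4 Collecting $Q$

**Lemma 5.** Started at $q_0$, the Fujishige–Wolfe algorithm inserts $q_1,\dots,q_k$ in this order, without minor cycles.

*Proof.* The points $q_s$ are continuous in $\varepsilon$, so we first compute at $\varepsilon=0$. There $Gh_1=h_1-ku$ and $Gh_s=h_s$ for $s\ge2$. These vectors are nonzero and pairwise orthogonal.

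For $1\le t\le k$, the vectors $\chi_1,\dots,\chi_t$ span the same space as $h_1,\dots,h_t$. So $\{q_0,\dots,q_t\}$ is affinely independent, with affine minimizer
$$w^t=-\sum_{s>t}4^{-s}h_s .$$
Since $h_s=2\chi_s-\chi_1$, its coefficients are
$$\lambda_0=\lambda_1=\tfrac12-\sum_{s=2}^t4^{-s},\qquad \lambda_s=2\cdot4^{-s}\quad(2\le s\le t).\tag{1}$$
All of them are positive. Also, $w^0=q_0$ is positive on $C$ and equals $-\pi<0$ on $K$.

For $0\le t<k$, the following strict inequalities hold.

- For $v\in K$, the coordinate $w^t_v$ is below all $C$-coordinates if $h_{t+1}(v)=1$, and above all of them otherwise. For $t\ge1$, this is because the first term of the sum dominates.
- We have $w^t_o<w^t_j$ for every $j\in[n+1]$, because $h_s(o)=1$ for all $s$ and $h_k(j)=-1$.

These inequalities and the positivity of the coefficients persist for small $\varepsilon>0$. The first inequality makes $G\chi_{t+1}$ the unique minimizer over $Z$. The second makes $0$ the unique minimizer over $Y$.

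Thus $q_{t+1}$ is the unique greedy vertex. It is improving because $q_0$ has gap zero, and $\{q_0,\dots,q_{t+1}\}$ is a corral. ∎

### 3.5 The projected dynamics

Let $\Pi$ be the orthogonal projection onto $L=(\operatorname{range}G)^\perp$. It depends smoothly on $\varepsilon$, since the $K$-block of $G$ is the identity. At $\varepsilon=0$, the vectors $a_j$ and $\beta$ lie in $L$. Moreover, $e_j-e_o=g_j-g_o+\varepsilon a_j$. Hence
$$\Pi a_j=a_j+O(\varepsilon),\qquad \Pi\beta=\beta+O(\varepsilon),\qquad \Pi(e_j-e_o)=\varepsilon\Pi a_j.\tag{2}$$

For a vertex $q$ with label $j$, put $\hat q=(q-q_0)/(\varepsilon\Lambda_j)$. The polytope $Z$ stays bounded and $\Lambda_j\ge\varepsilon^{-2}$. In the cut case, also $\Lambda_l/\Lambda_j\le\varepsilon$ for $l>j$. Therefore
$$\hat q=O(1/\varepsilon),\qquad \Pi\hat q=a_j+O(\varepsilon).\tag{3}$$

Consider an affine combination $x$ of $Q$ and some labelled vertices, with coefficients $\lambda$. Put $\zeta=\sum_{s=1}^k\lambda_s\chi_s$, and put $\xi_q=\Lambda_j\lambda_q/\varepsilon$ for each $q$ of label $j$. Then
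$$x=G(\zeta-\pi)+\varepsilon^2\Bigl(\sum_q\xi_q\hat q-\beta\Bigr),\qquad \Pi x=\varepsilon^2\Bigl(\sum_q\xi_q\Pi\hat q-\Pi\beta\Bigr).\tag{4}$$
This has the following consequence.

> **(∗)** If $\xi=O(1)$ and $x=O(\varepsilon)$, then all coefficients of $x$ on $Q$ are positive.

Indeed, (3) and (4) give $\zeta=\pi+O(\varepsilon)$, and the labelled vertices have coefficients $O(\varepsilon^3)$. So the coefficients on $Q$ tend to those in (1) with $t=k$.

Say that $S$ has *type* $F$ if it consists of $Q$ and one vertex of each label in $F$. Suppose the vectors $a_j$, $j\in F$, are independent. Then $S$ is affinely independent by (3).

Since $\zeta$ is unrestricted in the affine hull, $w_S$ lies in $L$, and its vector $\xi$ minimizes the norm of the second expression in (4). By (2) and (3),
$$\xi=\xi(F)+O(\varepsilon),\qquad w_S=\varepsilon^2\bigl(r(F)+O(\varepsilon)\bigr).\tag{5}$$
In particular, **if $F$ is positive, every set of type $F$ is a corral**, by (∗).

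By (W1), the gap of a vertex $q$ is $w_S\cdot(q-q_0)$. For $q$ of label $j$, equations (2), (3) and (5) give
$$w_S\cdot(q-q_0)=\varepsilon^3\Lambda_j\bigl(\rho_j(F)+O(\varepsilon)\bigr),\qquad w_S\cdot(e_j-e_o)=\varepsilon^3\bigl(\rho_j(F)+O(\varepsilon)\bigr).\tag{6}$$

**Proof of (a).** Let $S$ have type $\hat B$. It is a corral by Lemma 4(2). If $\bar c_j<0$, every vertex $q$ labelled $j$ is improving by (6).

On the segment from $w_S$ to $w_{S\cup\{q\}}$, the coefficients on $Q$ are positive by (5) and (∗). The vectors $\xi$ at its endpoints tend to $\xi(\hat B)$ and $\xi(\hat B\cup\{j\})$. By Lemma 4(3), the segment therefore has an interior point at which the vertex with the leaving label has coefficient zero and all other coefficients are positive.

The first minor cycle stops at this point and deletes that vertex. The remaining set represents the new feasible basis, so it is a corral. ∎

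**Proof of (b).** By (6), the gap of $p_j$ has the sign of $\bar c_j$ when $\bar c_j\ne0$. By (2), this gap is exactly $\varepsilon\Lambda_j\,w_S\cdot a_j$. It vanishes for $j\in\hat B$ by (W1). By the span statement in Lemma 4(2), it then vanishes whenever $\bar c_j=0$.

So the improving atoms are exactly the $p_j$ with $\bar c_j<0$. Part (a) and induction give the bijection. ∎

**Proof of (c).** Consider a corral of type $F$ at which $\rho_j(F)$ has a unique minimum over $j$, and this minimum is negative. By (6), every greedy vertex has the minimizing index as its label.

By Lemma 5, the algorithm reaches type $\emptyset$ after $k$ major cycles. By Lemma 4(1), it next adds the labels in $B_0$, and then the label $n+1$, without minor cycles. So it represents $B_0$ after exactly $k+m+1$ major cycles. Lemma 4(2) and part (a) finish the proof. ∎

For cut functions we need one more step, because the greedy vertex may repeat a label.

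**Lemma 6.** Let $Y=Y^{\rm cut}$. Let $F$ be positive, with $\rho_l(F)\ne0$ for all $l\notin F$, and let $j^*$ be the least index with $\rho_{j^*}(F)<0$. Let $q'$ be greedy at a corral $S$ of type $F$. Then either $q'$ has label $j^*$, or it has a label $j\in F$ and its major cycle deletes exactly the old vertex of label $j$.

*Proof.* By (6), the $Y$-part of $q'$ uses the segment $j^*$, and uses no segment $l\notin F$ with $l<j^*$. So its label is $j^*$ or lies in $F$. Each segment contributes a nonpositive amount to the gap of a greedy vertex. Hence
$$w_S\cdot(q'-q_0)\le\Lambda_{j^*}\,w_S\cdot(e_{j^*}-e_o)\le-\Omega(\varepsilon).\tag{7}$$

Suppose the label is $j\in F$. Let $x$ be any current point during the major cycle. Its coefficients $\xi_q$ are nonnegative. Let $\bar\xi\in\mathbb R^F$ collect their sums by label. From $\|\Pi x\|\le\|x\|\le\|w_S\|$ and (3)–(5),
$$\Bigl\|\sum_{l\in F}\bar\xi_la_l-\beta\Bigr\|\le\|r(F)\|+O\bigl(\varepsilon(1+\|\bar\xi\|)\bigr).$$
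The $a_l$ are independent, so $\bar\xi=O(1)$. The square of the left side equals $\|r(F)\|^2+\|\sum_l(\bar\xi_l-\xi_l(F))a_l\|^2$. Hence $\bar\xi=\xi(F)+O(\sqrt\varepsilon)$.

Together with (∗), this shows that only vertices of label $j$ can be deleted. By (W3), $q'$ is not deleted. It remains to exclude that $S\cup\{q'\}$ is a corral.

Suppose it is, with point $w'$. Then $w'\in L$, and $w'=\varepsilon^2(r(F)+O(\sqrt\varepsilon))$ by the estimate just proved.

The $Y$-part of a labelled vertex is a $0/1$ combination of the vectors $\Lambda_l(e_l-e_o)$, with its first $1$ at the label. We can therefore eliminate the indices of $F$ in increasing order, by subtracting from $q'-q_0$ integer multiples of the vectors $q-q_0$ with $q\in S$ labelled. The result is
$$z'+\sum_{l\notin F}n_l\Lambda_l(e_l-e_o),$$
where $z'=O(1)$ and the $n_l$ are integers independent of $\varepsilon$.

Both $w=w_S$ and $w=w'$ are orthogonal to the subtracted vectors. So both satisfy
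$$w\cdot(q'-q_0)=O(\varepsilon^2)+\varepsilon^3\sum_{l\notin F}n_l\Lambda_l\bigl(\rho_l(F)+O(\sqrt\varepsilon)\bigr).$$
By (7), some $n_l$ is nonzero. The term with the least such $l$ has order $\varepsilon^3\Lambda_l\ge\varepsilon$ and dominates all others. Thus $w'\cdot(q'-q_0)\ne0$, contradicting (W1). ∎

**Proof of (d).** After Lemma 5, Lemma 6 applies at every type $F\subseteq B_0$, and at every type $\hat B$ with $B$ feasible and not optimal. At these types an improving vertex exists, so the algorithm does not stop. By (W2), it cannot keep the same type forever. So it eventually inserts the label $j^*$.

By Lemma 4(1), these insertions first build $\hat B_0$ in increasing order. After that they are Bland's pivots, by Lemma 4(2) and part (a). ∎

Choosing first $\theta$ and then $\varepsilon$ as in §3.1 completes the proof of Theorem 1.

## 4. Proof of Theorem 2

This section is independent of Section 3 and has its own notation. As in [DHR], the algorithm is made to solve a subproblem, discard the solution, and solve a subproblem again.

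### 4.1 The instance

Let $n=N-3$ and $V=[N]$. Give the nodes the signs
$$\sigma_v=(-1)^v\ \ (v\le n),\qquad \sigma_{n+1}=\sigma_{n+2}=-1,\qquad \sigma_N=+1 .$$
The edges are all pairs of opposite sign in $[n+2]$, together with $\{n+1,N\}$ and $\{n+2,N\}$.

The *level* of an edge is its larger endpoint. Order the $m$ edges by increasing level, and within a level by decreasing smaller endpoint. Put
$$M=5N,\qquad K=2NM^N,\qquad R=2NK,\qquad b_v=\sigma_vM^v .$$
The capacities $u_a$ of the edges, in this order, are $R^m,R^{m-1},\dots,R$.

For an edge $a$ with positive end $s$ and negative end $t$, put $g_a=e_t-e_s$. Our cut function and its base polytope are
$$f(X)=b(X)+\sum_au_a[t\in X,\ s\notin X],\qquad P(f)=b+\sum_a[0,u_a]\,g_a .$$
All numbers have $O(N^3\log N)$ bits.

Each vertex is uniquely of the form $b+\sum_{a\in T}u_ag_a$ for an edge set $T$. The point $b$ is a vertex, since it uniquely maximizes $\sigma\cdot x$. The *lead* of any other vertex is the first edge of its set $T$.

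Call $a$ *violated* at $w$ if $w\cdot g_a<0$. A greedy vertex uses every violated edge and no edge with $w\cdot g_a>0$. In particular, no edge preceding its lead is violated.

Every $x=b+\sum_a\varphi_ag_a\in P(f)$ satisfies
$$\sigma_vx_v\le M^v\quad\text{for all }v.\tag{8}$$
Since $\sigma\cdot g_a=-2$ and $\|b\|_1\le2M^N$, its total flow satisfies
$$\Phi(x):=\sum_a\varphi_a=\tfrac12\,\sigma\cdot(b-x)\le M^N+\tfrac12\sqrt N\,\|x\|.\tag{9}$$

Call a corral *anchored* if it contains $b$. In that case $\|w_S\|\le\|b\|$. Conversely, $\|w_S\|\le\|b\|$ gives $\Phi(w_S)\le K$ by (9). Every vertex other than $b$ has $\Phi\ge R>K$, so such a corral contains $b$. By (W2), **once a corral is anchored, all later corrals are anchored.**

### 4.2 Anchored corrals

Let $S$ be anchored, let $w=w_S$, and let $F$ be the set of leads of its vertices. Let $\operatorname{top}(v)$ be the largest node in the component of $v$ in the graph $(V,F)$. Call $h$ a *centre* if $\operatorname{top}(h)=h$.

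**Lemma 7.**

1. Every component of $(V,F)$ is a star around its largest node. In particular, the larger end of each edge of $F$ is a centre.
2. If $h$ is a centre, $\{v,h\}$ is an edge, and $\operatorname{top}(v)<h$, then $\{v,h\}$ is violated.
3. If $h\le n+2$ is a centre and no edge of level $h$ is violated, then no edge of $F$ lies inside $[h-1]$.

*Proof.* Every edge satisfies $|w\cdot g_a|\le2\|b\|\le K$. The capacities of all edges after $a$ sum to at most $2u_a/R$. If $q\in S$ has lead $a$, then $w\cdot(q-b)=0$ by (W1). Hence
$$|w\cdot g_a|\le2K/R=1/N\qquad(a\in F).$$

Let $\varphi$ be the flow obtained by writing $w$ as a convex combination of $S$. In each vertex, the edges other than the lead carry at most a fraction $2/R$ of the total flow. Hence
$$\sum_{a\notin F}\varphi_a\le2\Phi(w)/R\le1/N.$$

Let $C$ be a component, with largest node $h$. By the first estimate, the coordinates of $w$ on $C$ differ by at most $(N-1)/N$. By the second, $|w(C)-b(C)|\le1/N$. So $|w_v-b(C)/|C||\le1$ for all $v\in C$. Moreover,
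$$4M^{h-1}\le\frac{M^h-2M^{h-1}}N\le\frac{\sigma_h\,b(C)}{|C|}\le M^h .$$
Therefore
$$2M^{h-1}<\sigma_hw_v\le2M^h\qquad\text{whenever }\operatorname{top}(v)=h.\tag{10}$$

By (8) and (10), every $v\in C\setminus\{h\}$ has sign $-\sigma_h$. Edges join opposite signs, so $C$ is a star around $h$. This proves part 1.

In part 2, (10) gives $\sigma_hw_h>2M^{h-1}\ge|w_v|$. Hence $w\cdot g_{\{v,h\}}=\sigma_h(w_v-w_h)<0$.

For part 3, an edge of $F$ inside $[h-1]$ has an end $v$ of sign $-\sigma_h$. By part 1, $\operatorname{top}(v)<h$. Then $\{v,h\}$ is an edge, and it is violated by part 2. ∎

### 4.3 The Fibonacci recursion

Fix a run with corrals $S_0,S_1,\dots$. At an anchored time $t$, let $F_t$ be the set of leads in $S_t$. Let $\ell_t$ be the lead of the vertex inserted at that time, if there is one. This vertex is not $b$, because $b$ has gap zero. By (W3),
$$\ell_t\in F_{t+1}\subseteq F_t\cup\{\ell_t\}.\tag{11}$$
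The final corral is anchored, since its point has norm at most $\|b\|$. At that corral $b$ is greedy, so no edge is violated.

Call time $t$ *$h$-clean* if it is anchored and no edge of $F_t$ meets $[h]$. Put $L_h=\mathrm{Fib}_{h+1}-1$. Then $L_0=L_1=0$ and $L_h=L_{h-1}+1+L_{h-2}$.

**Lemma 8.** Let $0\le h\le n$. After an $h$-clean time, the next $L_h$ major cycles exist, and they insert vertices whose leads have level at most $h$.

*Proof.* We use induction on $h$. The cases $h\le1$ are trivial. Let $h\ge2$, and let $t$ be $h$-clean.

Let $t'\ge t$ be the first time at which the algorithm stops or inserts a lead of level at least $h$. By induction, $t'\ge t+L_{h-1}$.

By (11), every edge of $F_{t'}$ that meets $[h]$ lies inside $[h-1]$. So $h$ and $h-1$ are both centres at time $t'$. By Lemma 7(2), the edge $\{h-1,h\}$ is violated. It is the first edge of level $h$. Hence the algorithm does not stop, and $\ell_{t'}=\{h-1,h\}$.

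In particular, no edge of level $h-1$ is violated at time $t'$. By Lemma 7(3), no edge of $F_{t'}$ lies inside $[h-2]$. So every edge of $F_{t'}$ meeting $[h-2]$ has larger end $h-1$.

At time $t'+1$, the node $h-1$ is joined to $h$ and is no longer a centre. By Lemma 7(1), all those edges have disappeared. Thus $t'+1$ is $(h-2)$-clean, and induction supplies $L_{h-2}$ further major cycles. ∎

This already gives an exponential run from the vertex $b$. The last three nodes handle all other starts.

### 4.4 Arbitrary starting vertices

Let the run start at any vertex, and let $t_0$ be its first anchored time. Call a vertex *light* if its lead has level $N$. A light vertex uses only the last two edges, whose capacities are $R^2$ and $R$.

**Claim.** $S_{t_0}$ contains at most one light vertex.

*Proof.* Suppose a light vertex belongs to $S_t$ for some $t<t_0$. Its norm is at most $2M^N+\sqrt2(R^2+R)\le2R^2$.

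Let $w$ be the point at any time in $[t,t_0)$. By (W2), $\|w\|\le2R^2$, so (9) gives $\Phi(w)\le NR^2\le R^3/2$. The corral at this time does not contain $b$, and each of its vertices that is not light has $\Phi\ge R^3$. So the light vertices have total coefficient at least $1/2$. Consequently,
$$w_N\le M^N-R/2<-M^N<\min\{w_{n+1},w_{n+2}\},$$
where the last inequality follows from (8).

Both edges of level $N$ thus have $w\cdot g_a>0$, and the inserted vertex is not light. Vertices enter one at a time, so no second light vertex appears up to time $t_0$. ∎

By the claim, $F_{t_0}$ misses an edge of level $N$. At the final time no edge is violated, and $N$ is always a centre. By Lemma 7(1) and (2), both edges of level $N$ then belong to $F$.

So there is a time $t\ge t_0$ such that $F_{t+1}$ contains both edges and $F_t$ does not. By (11), $\ell_t=\{h,N\}\notin F_t$ for some $h\in\{n+1,n+2\}$.

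The only larger neighbour of $h$ is $N$, so $h$ is a centre at time $t$. No edge of level $h$ is violated, because these edges precede $\ell_t$. By Lemma 7(3), no edge of $F_t$ lies inside $[n]$. By (11), the same holds for $F_{t+1}$.

At time $t+1$, neither $n+1$ nor $n+2$ is a centre. So no edge of $F_{t+1}$ joins either of them to $[n]$. The node $N$ has no neighbour in $[n]$. Hence $t+1$ is $n$-clean.

By Lemma 8, the run has at least $1+L_n=\mathrm{Fib}_{N-2}$ major cycles. This proves Theorem 2. ∎

## 5. Proof of Theorem 3

Let $p$ be the starting atom. For a set $X$ of other atoms, let $w(X)$ be the minimum-norm point of $\operatorname{conv}(X\cup\{p\})$, and put $\nu(X)=\|w(X)\|$. Call $X$ *essential* if $\nu(X-x)>\nu(X)$ for every $x\in X$.

**Lemma 9.** If $X$ is essential and $x\in X$ minimizes $\nu(X-x)$, then $X-x$ is essential.

*Proof.* Otherwise, some $y\in X-x$ has $\nu(X-x-y)=\nu(X-x)$. Then
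$$\nu(X-x)\le\nu(X-y)\le\nu(X-x-y)=\nu(X-x).$$
Minimum-norm points are unique, so $w(X-x)=w(X-x-y)=w(X-y)$. No atom of $(X-x)\cup(X-y)\cup\{p\}=X\cup\{p\}$ is improving at this point. Thus $\nu(X)=\nu(X-x)$, a contradiction. ∎

Choose an inclusion-minimal $X$ for which $w(X)$ is the global optimum. It is essential, and $k=|X|\le D+1$ by Carathéodory's theorem. Repeated use of Lemma 9 orders $X$ as $x_1,\dots,x_k$ so that the sets $X_i=\{x_1,\dots,x_i\}$ satisfy
$$\nu(X_i)<\nu(X_{i-1})=\min_{y\in X_i}\nu(X_i-y).\tag{12}$$
Order the atoms as $p,x_1,\dots,x_k$, followed by the rest. Finding this order takes polynomially many convex quadratic programs, each solvable exactly in polynomial time [KTK].

Suppose the current corral lies in $X_{i-1}\cup\{p\}$ and has point $w(X_{i-1})$. This holds initially for $i=1$. None of $p,x_1,\dots,x_{i-1}$ is improving, and $x_i$ is improving by (12). So $x_i$ is inserted.

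The norm drops below $\nu(X_{i-1})$. By (12), every corral inside $X_i\cup\{p\}$ with such a norm contains all of $X_i$.

If $p$ is not improving now, the current point is $w(X_i)$ by (W1). Otherwise $p$ is inserted next. By the preceding observation and (W3), the resulting corral is $X_i\cup\{p\}$, whose point is $w(X_i)$.

So each index $i$ costs at most two major cycles, and the method stops within $2k\le2D+2$ major cycles. ∎
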